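\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\mup}{\boldsymbol{\mu}}
\newcommand{\up}{u_{\mup}}
\newcommand{\cond}{\boldsymbol{\sigma}}
\newcommand{\adve}{\boldsymbol{b}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\mindim}{n_{\min}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Optimal stability rates for autoencoders]{Optimal stability rates for autoencoders in the Reduced Order Modelling of parameter dependent PDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Reduced order models based on autoencoders describe the solutions of a PDE with $p$ parameters by means of a few latent variables. For Lipschitz parametric maps, Franco, Manzoni and Zunino proved that $2p+1$ variables suffice, with no control on the stability of the encoder and the decoder. We determine the optimal trade-off between latent dimension, stability and accuracy. If the parametric map is $\alpha$-H\"older and the product of the Lipschitz constants of encoder and decoder is at most $\gamma$, then the worst-case error with $n$ latent variables is $\gamma^{-\kappa+o(1)}$, where $\kappa=\max\{0,\lceil n/2\rceil\alpha/p-1\}$. In the Lipschitz case, the dimension $2p+1$ cannot be lowered, and it yields the rate $1/p$, whereas linear encoders cannot exceed $1/(2p)$. The main step is to show that every $N$-point metric space embeds into $\R^n$ with distortion $N^{1/\lceil n/2\rceil+o(1)}$. This closes the gap, in odd dimensions, between the exponents of Matou\v{s}ek's upper and lower bounds of 1990. We apply the results to second order elliptic PDEs.
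\end{abstract}
\maketitle

\section*{Introduction}

Design, control and uncertainty quantification often require solving the same Partial Differential Equation (PDE) for many values of a parameter. A model case is
\begin{equation}
\label{eq:pde}
\begin{cases}
-\textnormal{div}(\cond_{\mup}\nabla u)+\adve_{\mup}\cdot\nabla u=f_{\mup} & \text{in }\Omega,\\
u=0 & \text{on }\partial\Omega,
\end{cases}
\end{equation}
where $\mup$ ranges over a compact set $\Theta\subset\R^p$ and the solution $\up$ belongs to a Banach space $(V,\|\cdot\|)$.

Reduced Order Models (ROMs) lower the cost of this task by compressing the \textit{solution manifold} $\cS:=\{\up\}_{\mup\in\Theta}$. An autoencoder does so through an encoder $\Psi'$, which assigns $n$ latent variables to each solution, and a decoder $\Psi$, which reconstructs the solution from them. The best possible accuracy is the nonlinear width of \cite{dhm},
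\[
\delta_n(\cS):=\inf_{\Psi'\in\mathcal{C}(\cS,\R^n),\;\Psi\in\mathcal{C}(\R^n,V)}\;\sup_{u\in\cS}\|u-\Psi(\Psi'(u))\|.
\]
Franco, Manzoni and Zunino \cite{fmz} introduced the \textit{minimal latent dimension} $\mindim(\cS)$, the least $n$ such that $\delta_n(\cS)=0$. Working in Hilbert spaces, they proved \cite[Theorem 3]{fmz} that
\begin{equation}
\label{eq:fmz}
\mindim(\cS)\le 2p+1\qquad\text{if $\mup\mapsto\up$ is Lipschitz continuous.}
\end{equation}
The theory has since been extended to random fields \cite{ffmz} and to trained convolutional architectures \cite{fb}.

The proof of \eqref{eq:fmz} rests on the Menger--N\"obeling theorem and produces maps that are merely continuous. In computations, the latent variables are only known approximately, so one also needs to know how much the decoder amplifies their errors. Following Cohen, DeVore, Petrova and Wojtaszczyk \cite{cdpw}, we therefore consider, for $\gamma\ge1$, the \textit{stable width}
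\begin{equation}
\label{eq:stable}
\delta_{n,\gamma}(\cS):=\inf_{\substack{\Psi':V\to\R^n,\;\textnormal{Lip}(\Psi')\le1\\ \Psi:\R^n\to V,\;\textnormal{Lip}(\Psi)\le\gamma}}\;\sup_{u\in\cS}\|u-\Psi(\Psi'(u))\|.
\end{equation}
The analysis in \cite{cdpw} keeps $\gamma$ fixed and lets $n$ grow. The bound \eqref{eq:fmz} raises the opposite question: for a fixed small $n$, how fast does the error decay as $\gamma$ grows? Lower bounds on the sensitivity of decoders in this regime, based on covering numbers, are discussed in \cite{migliore}.

\subsection*{Our contribution}
We find the exact exponent of decay for every latent dimension, every number of parameters and every H\"older exponent $0<\alpha\le1$. In the worst case over $\alpha$-H\"older parametric maps,
\begin{equation}
\label{eq:main}
\delta_{n,\gamma}(\cS)=\gamma^{-\kappa+o(1)}\quad\text{as }\gamma\to+\infty,\qquad
\kappa:=\max\left\{0,\;\left\lceil\frac n2\right\rceil\frac{\alpha}{p}-1\right\}.
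\end{equation}
The upper bound holds in any Banach space, with constants that do not depend on the space, and it requires neither injectivity nor differentiability.

For $\alpha=1$, the exponent $\kappa$ is positive exactly when $n\ge2p+1$. Thus \eqref{eq:main} contains \eqref{eq:fmz}, and adds that $2p+1$ latent variables give accuracy $\varepsilon$ with $\gamma=\varepsilon^{-p-o(1)}$. To our knowledge, the best estimate that follows from earlier results is $\gamma=\varepsilon^{-2p-o(1)}$. We also show that the exponent $2p$ cannot be improved with linear encoders, and that $2p$ latent variables may fail for any continuous encoder.

The main new result is Theorem \ref{th:finite}, on the embedding of finite metric spaces in odd dimensions. Theorem \ref{th:entropy} converts it into a bound for stable widths. Theorem \ref{th:param} is the precise form of \eqref{eq:main}, and Theorem \ref{th:pde} treats problem \eqref{eq:pde}. Our lower bounds have no loss in the exponent, while the upper bounds lose a factor $\gamma^\eta$, with $\eta>0$ arbitrarily small, that we have not been able to remove.

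Section \ref{sec:background} fixes the notation and reviews the known results. Section \ref{sec:stable} contains the four theorems, first in an abstract setting and then for parametrized PDEs. Section \ref{sec:conclusions} discusses what remains open. The auxiliary lemmas are proved in the Appendix.

\section{General background}
\label{sec:background}

\subsection{Stability of autoencoder based ROMs}
Throughout the paper, $|\cdot|$ is the maximum norm on a coordinate space, and balls are closed. A map $F$ on a metric space $(X,d_X)$ has \textit{distortion} at most $D$ if, after rescaling, $d_X(x,y)/D\le|F(x)-F(y)|\le d_X(x,y)$ for all $x,y$.

Since the latent variables can be rescaled, only the product of the two Lipschitz constants matters in \eqref{eq:stable}. Up to the choice of the latent norm, $\delta_{n,\gamma^2}$ is the width denoted by $\bar\delta_{n,\gamma}$ in \cite{cdpw}. Clearly $\delta_n\le\delta_{n,\gamma}$, and $\delta_{n,\gamma}(t\cS)=t\,\delta_{n,\gamma}(\cS)$ for $t>0$.

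In the ROM of \cite{fmz}, a further network $\phi$ approximates the reduced map $\mup\mapsto\Psi'(\up)$, and the output is $\Psi(\phi(\mup))$. With our normalization, the reduced map inherits the H\"older constant of the parametric map, and
\[
\|\up-\Psi(\phi(\mup))\|\le\|\up-\Psi(\Psi'(\up))\|+\gamma\,|\Psi'(\up)-\phi(\mup)|.
\]
Hence $\gamma$ dictates how accurately $\phi$ has to be trained.

\subsection{Methods based on random projections}
Quantitative encodings are usually obtained from generic linear maps. For a compact set of box dimension $b$ in a Euclidean space, almost every linear map into $\R^n$, $n>2b$, is injective and has an inverse that is H\"older of every exponent below $1-2b/n$; see \cite{hk}, and \cite{hk,mr} for versions in infinite dimensions.

For finite sets, Matou\v{s}ek \cite{matousek} combined Bourgain's embedding with a random projection. He proved that, for fixed $n\ge3$, the least distortion $D_n(N)$ with which all $N$-point metric spaces embed into $\R^n$ satisfies
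\begin{equation}
\label{eq:matousek}
c_nN^{1/\lceil n/2\rceil}\le D_n(N)\le C_nN^{2/n}(\log N)^{3/2},\qquad N\ge2,
\end{equation}
and that $D_1(N)\le CN$; see also \cite[Section 1]{ms}. The exponents agree for even $n$, but not for odd $n$. For $n=3$, they are $1/2$ and $2/3$.

Applying \eqref{eq:matousek} to a net of $\cS$, as in Theorem \ref{th:entropy} below, gives the rate $n\alpha/(2p)-1$. So for even $n$ the upper bound in \eqref{eq:main} follows from known results. The new case is that of odd $n$, which includes the dimension $2p+1$.

\subsection{Classical tools}
Besides \eqref{eq:matousek}, we use the following results.
\begin{itemize}
\item[(T1)] \textit{McShane extension} \cite{mcshane}. An $\alpha$-H\"older map, $0<\alpha\le1$, from a subset of a metric space into $(\R^r,|\cdot|)$ extends to the whole space with the same constant.
\item[(T2)] \textit{Vector valued extension} \cite{jls}. An $L$-Lipschitz map from a subset of $\R^n$ into a Banach space has a $CnL$-Lipschitz extension to $\R^n$, with $C$ universal.
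\item[(T3)] \textit{Van Kampen--Flores theorem} \cite[Section 5.1]{bu}. If $\Sigma$ is the $k$-skeleton of a $(2k+2)$-simplex, then every continuous map $\Sigma\to\R^{2k}$ takes the same value at two points that lie in disjoint faces.
\item[(T4)] \textit{Lov\'asz local lemma} \cite[Chapter 5]{as}. Consider finitely many events of probability at most $a$, each determined by some members of a family of independent random variables. If each event shares variables with at most $b$ events, itself included, and $\mathrm{e}ab\le1$, then with positive probability none of them occurs.
\end{itemize}

\section{Stable Nonlinear Dimensionality Reduction}
\label{sec:stable}

We first deal with finite sets, then with arbitrary compact sets. Parametric maps enter in Section \ref{sec:param}.

\subsection{Finite sets and stable widths}
The next theorem shows that the lower bound in \eqref{eq:matousek} gives the correct exponent in every dimension.

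\begin{theorem}
\label{th:finite}
For every $n\ge1$ and $\eta>0$ there is $C=C(n,\eta)$ such that every $N$-point metric space embeds into $\R^n$ with distortion at most
\[
C\,N^{1/\lceil n/2\rceil+\eta}.
\]
\end{theorem}

Let $n=2k-1$. The proof makes two passes through the scales. Going upward, we build covers of multiplicity at most $k$, so that the space looks $(k-1)$-dimensional at each scale. Going downward, we put their nerves in general position. A single packing content controls both passes.

Several ingredients have precedents. Covers of bounded multiplicity at all scales come from the theory of the Nagata dimension \cite{ls}. That a small $k$-dimensional content gives covers of multiplicity $k$ is the principle behind the width inequality of \cite{llnr}, and related randomized decompositions of graphs appear in \cite{linialsaks}. The use of general position at two scales, first to spread simplices and then to separate them, is due to Gromov and Guth \cite{gg}.

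\begin{proof}
It suffices to consider $n=2k-1$ and $N\ge2$. The case $k=1$ is known, so let $k\ge2$. Fix a real $s\in(k-1,k)$ and an integer $m\ge3$ such that
\[
1/s+2/m<1/k+\eta.
\]
Note that $s>1$. Set $\lambda:=\log_2(16N)$. In this proof and in Appendices \ref{app:covers} and \ref{app:maps}, constants depend only on $k,m,s$. By \eqref{eq:matousek} in dimension $m$, it is enough to embed any $N$-point set $X\subset\R^m$ into $\R^n$ with distortion at most $C\lambda^CN^{1/s}$.

\medskip\noindent\textit{The content.}
A dyadic cube is a set $Q=\ell\,(z+[0,1)^m)$, where $z\in\mathbb{Z}^m$ and the side $\ell=\ell(Q)$ is an integer power of $2$. Its \textit{neighbors} are the $3^m$ dyadic cubes of the same side that touch it, $Q$ included. For a family $\cF$ of nonempty subsets of $X$, let $\cQ(\cF)$ be the set of dyadic cubes $Q$ that meet some $B\in\cF$ with $\diam B\ge\ell(Q)$. We define the \textit{content}
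\[
P(\cF):=\sum_{Q\in\cQ(\cF)}\ell(Q)^s.
\]
For a single set we write $P(Y):=P(\{Y\})$, and $P(\emptyset):=0$. The content is monotone in $Y$, and it is monotone and subadditive in $\cF$. If $\Delta$ is the largest diameter of a member of $\cF$, then
\begin{equation}
\label{eq:content}
(\Delta/2)^s\le P(\cF)\le 2N\Delta^s.
\end{equation}

Join two points of $X$ when they share a member of $\cF$. Let $\rho_{\cF}$ be the resulting graph distance, possibly infinite, and let $\cF^{[M]}$ be the family of all $\rho_{\cF}$-balls of radius $M$. We use the following terminology.
\begin{itemize}
\item For an integer $K\ge2$, we write $\cF\prec_K\cU$ if every member of $\cF^{[14kK]}$ is contained in a member of $\cU$, and no point lies in more than $k$ members of $\cU$.
\item A map $F:X\to\R^n$ is \textit{$(\cU,\tau)$-flat} if $\diam F(U)\le\tau$ for all $U\in\cU$.
\item It is \textit{$(\tau,T)$-thin} if $P(F^{-1}(B))\le T$ for every ball $B$ of radius $11\tau$.
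\end{itemize}
The two claims below describe one step of each pass. They are proved in Appendices \ref{app:covers} and \ref{app:maps}.

\medskip\noindent\textbf{Claim 1.} \textit{There is a constant $C_0\ge2$ with the following property. For every family $\cF$, integer $K\ge2$ and $\tau>0$, there is a cover $\cU$ of $X$ such that $\cF\prec_K\cU$, any two points at distance at most $\tau$ share a member of $\cU$, and}
\[
P(\cU)\le C_0\left(K^{s-1}P(\cF)+N\tau^s\right).
\]

\noindent\textbf{Claim 2.} \textit{There are a constant $C_1\ge1$ and integers $K_1,K_2\ge2C_0$, with $R:=K_1K_2\le C\lambda^C$, for which the following holds. Let $\tau,T>0$ and}
\[
\cU''\prec_{K_2}\cU'\prec_{K_1}\cU,\qquad P(\cU')\le T,\qquad P(\cU)\le T.
\]
\textit{If $F$ is $(\cU,\tau)$-flat and $(\tau,C_1R^sT)$-thin, then there is a map $F''$ that is $(\cU'',\tau/R)$-flat and $(\tau/R,C_1T)$-thin, with $|F''-F|\le4\tau$ on $X$.}

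\medskip\noindent\textit{The upward pass.}
Let $D:=2R(2C_0C_1N)^{1/s}$. Choose $\tau_0>0$ so that $D\tau_0$ is smaller than every nonzero distance in $X$, and set
\[
\tau_j:=R^j\tau_0,\qquad T_j:=2C_0N\tau_j^s.
\]
Fix $J$ with $\tau_J\ge\diam X$, and let $\cU_0$ consist of the singletons, so that $P(\cU_0)=0$. Given $\cU_{j-1}$, apply Claim 1 first with $(K,\tau)=(K_2,K_2\tau_{j-1})$ and then with $(K,\tau)=(K_1,\tau_j)$. This gives
\[
\cU_{j-1}\prec_{K_2}\cU_j'\prec_{K_1}\cU_j.
\]
When $K\ge2C_0$, Claim 1 turns the bound $P(\cF)\le2C_0N(\tau/K)^s$ into
\[
P(\cU)\le C_0N\tau^s(2C_0/K+1)\le2C_0N\tau^s.
\]
By induction, $P(\cU_j')\le T_j$ and $P(\cU_j)\le T_j$ for all $j\ge1$.

\medskip\noindent\textit{The downward pass.}
We construct maps $F_J,\dots,F_0$ such that $F_j$ is $(\cU_j,\tau_j)$-flat and $(\tau_j,C_1T_{j+1})$-thin. By \eqref{eq:content}, we may take $F_J\equiv0$. Since $T_{j+1}=R^sT_j$, Claim 2 with $T=T_j$ produces $F_{j-1}$ from $F_j$. Let $F:=F_0$. As $R\ge16$,
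\begin{equation}
\label{eq:drift}
|F-F_j|\le4\sum_{i\le j}\tau_i\le5\tau_j.
\end{equation}

\noindent\textit{The distortion.}
Let $x\ne y$. Take the least $j$ with $|x-y|\le\tau_j$, and note that $1\le j\le J$. The two points share a member of $\cU_j$, so flatness and \eqref{eq:drift} give
\[
|F(x)-F(y)|\le11\tau_j\le11R\,|x-y|.
\]
Now take the largest $j$ with $D\tau_j<|x-y|$, and note that $0\le j<J$. By thinness and \eqref{eq:content}, the preimage under $F_j$ of a ball of radius $11\tau_j$ has diameter at most $2(C_1T_{j+1})^{1/s}=D\tau_j$. Hence $|F_j(x)-F_j(y)|>11\tau_j$, and \eqref{eq:drift} gives
\[
|F(x)-F(y)|>\tau_j\ge\frac{|x-y|}{RD}.
\]
The distortion of $F$ is therefore at most $11R^2D\le C\lambda^CN^{1/s}$.
\end{proof}

To pass to compact sets, we embed a net and extend both the embedding and its inverse, as in \cite{cdpw}.

\begin{theorem}
\label{th:entropy}
For every $n\ge1$ and $\eta>0$ there is $C=C(n,\eta)\ge1$ with the following property. If a compact subset $\cS$ of a Banach space $V$ is covered by $N$ balls of radius $r$, then
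\[
\delta_{n,\gamma}(\cS)\le2\gamma r,\qquad\text{where }\gamma:=C\,N^{1/\lceil n/2\rceil+\eta}.
\]
\end{theorem}

\begin{proof}
Embed the set of centers by Theorem \ref{th:finite}, and normalize the embedding to be $1$-Lipschitz. By (T1), it extends to a $1$-Lipschitz map $\Psi':V\to\R^n$. By (T2), its inverse extends to a $\gamma$-Lipschitz map $\Psi:\R^n\to V$, provided $C$ is large enough. If $x$ is a center and $\|u-x\|\le r$, then $\Psi(\Psi'(x))=x$ and thus $\|u-\Psi(\Psi'(u))\|\le(1+\gamma)r$.
\end{proof}

\subsection{Application to Parametrized PDEs}
\label{sec:param}
Fix $0<\alpha\le1$. We call a map $\mup\mapsto\up$ from a compact set $\Theta\subset[0,1]^p$ into a Banach space $V$ \textit{admissible} if
\[
\|\up-u_{\mup'}\|\le|\mup-\mup'|^\alpha\qquad\forall\mup,\mup'\in\Theta.
\]
Every $\alpha$-H\"older map on a compact subset of $\R^p$ is of this form after a translation and a change of units.

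\begin{theorem}
\label{th:param}
Let $p,n\ge1$, $k:=\lceil n/2\rceil$ and $\kappa:=\max\{0,k\alpha/p-1\}$. The image $\cS$ of any admissible map satisfies:
\begin{itemize}
\item[a1)] $\delta_{n,\gamma}(\cS)\le C\gamma^{-\kappa+\eta}$ for all $\gamma\ge1$ and $\eta>0$, where $C=C(n,p,\alpha,\eta)$;
\item[a2)] $\mindim(\cS)\le2\lfloor p/\alpha\rfloor+1$.
\end{itemize}
Conversely, let $\Theta=[0,1]^p$ and $\dim V\ge2k+3$. There is $c=c(n,p,\alpha)>0$ such that:
\begin{itemize}
\item[b1)] if $k>p/\alpha$, then for each $\gamma\ge1$ some admissible map has $\delta_{n,\gamma}(\cS)\ge c\gamma^{-\kappa}$;
\item[b2)] if $k\le p/\alpha$, then some admissible map has $\delta_n(\cS)\ge c$. In particular, equality can occur in \textnormal{(a2)};
\item[b3)] if $n>2p/\alpha$, then for each $\gamma\ge1$ there is an admissible map for which the infimum in \eqref{eq:stable}, restricted to linear encoders, is at least $c\gamma^{1-n\alpha/(2p)}$.
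\end{itemize}
\end{theorem}

\begin{proof}
a1) A constant decoder has error at most $1$, so we may assume that $\gamma$ is large. Divide $[0,1]^p$ into $\lfloor N^{1/p}\rfloor^p$ equal cubes, and pick a point of $\Theta$ in each cube that contains one. This shows that $N$ balls of radius $(2N^{-1/p})^\alpha$ cover $\cS$. Apply Theorem \ref{th:entropy} with some $\eta'>0$ and with the largest $N$ for which $CN^{1/k+\eta'}\le\gamma$. We get
\[
\delta_{n,\gamma}(\cS)\le4\gamma N^{-\alpha/p}\le C'\gamma^{1-\alpha/(p/k+p\eta')}.
\]
For $\kappa>0$, the exponent tends to $-\kappa$ as $\eta'\to0$. For $\kappa=0$, the constant decoder suffices.

\smallskip
a2) For $n=2\lfloor p/\alpha\rfloor+1$ we have $\kappa>0$, and we let $\gamma\to+\infty$ in (a1).

\smallskip
For the lower bounds, we use an Auerbach basis to identify $\R^{2k+3}$ with a subspace of $V$ on which $|x|\le\|x\|\le(2k+3)|x|$. Let $\Sigma\subset\R^{2k+3}$ be the $k$-skeleton of the simplex spanned by the coordinate vectors. Points in disjoint faces are at distance at least $1/(k+1)$. Since $n\le2k$, (T3) implies that
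\begin{equation}
\label{eq:flores}
\sup_{u\in\Sigma}\|u-\Psi(\Psi'(u))\|\ge\frac1{2k+2}
\end{equation}
for every continuous encoder into $\R^n$ and every decoder. Fix a Lipschitz map $\pi:\R^k\to\R^{2k+3}$ with $\Sigma\subset\pi([0,1]^k)$. To obtain one, map disjoint small simplices of the cube affinely onto the $k$-faces of $\Sigma$ and apply (T1).

\smallskip
b1) Let $J\ge1$ and $h:=2^{-pJ}$. Lemma \ref{lem:digits}, with $r=k$ and $\theta=1$, gives a map $v:[0,1]^p\to\R^k$ with H\"older constant at most $Ch^{-\kappa}$ whose image contains the grid of mesh $h$ in $[0,1)^k$. Every point of $\Sigma$ is then within $Ch$ of the image of $\pi\circ v$. If a pair as in \eqref{eq:stable} has error $E$ on this image, its error on $\Sigma$ is at most $E+C\gamma h$.

Choose the least $J\ge1$ with $C\gamma h\le1/(4k+4)$. Then $E\ge1/(4k+4)$ by \eqref{eq:flores}, while the H\"older constant of $\pi\circ v$ is at most $C'\gamma^\kappa$. Dividing the map by $C'\gamma^\kappa$ proves the statement.

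\smallskip
b2) By \eqref{eq:flores}, it suffices to find an $\alpha$-H\"older map $v:[0,1]^p\to\R^k$ whose image contains $[0,1]^k$, and to rescale $\pi\circ v$. For $k\le p$, which covers the Lipschitz case, take a coordinate projection. For $k<p/\alpha$, use Lemma \ref{lem:digits} with $r=k$, $\theta=1$ and $J=\infty$. For $k=p/\alpha>p$, we use the existence of a $(p/k)$-H\"older surjection $[0,1]^p\to[0,1]^k$. This is classical for $p=1$, and it is proved in \cite{bp,shchepin} for $p\ge2$. Taking $n=2\lfloor p/\alpha\rfloor$ gives equality in (a2).

\smallskip
b3) Let $h:=4^{-pJ}$ and $H:=h^{1-n\alpha/(2p)}\ge1$. Take the set $\Gamma$ and the map $v$ of Lemma \ref{lem:digits}, with $r=n$ and $\theta=2$. Then $\Gamma+2^p\Gamma$ is the grid of mesh $h$ in $[0,1)^n$, and $v$ has H\"older constant at most $CH$. For $1\le j\le n+1$, let $\iota_j:\R^n\to\R^{n+1}\subset\R^{2k+3}$ insert a zero in position $j$, and set
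\[
A_j:=\iota_j(2\Gamma),\qquad B_j:=\iota_j\big((1,\dots,1)-2^{p+1}\Gamma\big)-e_j.
\]
The difference set $A_j-B_j$ is $2h$-dense in the face $\{x_j=1\}$ of $[-1,1]^{n+1}$.

Place copies of $v$ on $2n+2$ fixed disjoint closed subcubes of $[0,1]^p$, compose them with the affine maps above, and extend by (T1). The pieces are bounded by $CH$, so the resulting map has H\"older constant at most $CH$. Its image contains all the sets $A_j$ and $B_j$.

A linear encoder vanishes at some point $z$ of one of the $n+1$ faces. Pick $u,u'$ in the image with $|u-u'-z|\le2h$. Then $|\Psi'(u)-\Psi'(u')|\le Ch$, so the reconstruction error $E$ satisfies
\[
1-2h\le\|u-u'\|\le2E+C\gamma h.
\]
The least $J\ge1$ with $2h+C\gamma h\le1/2$ gives $E\ge1/4$ and $H\le C'\gamma^{n\alpha/(2p)-1}$. We conclude by rescaling, as in (b1).
\end{proof}

\noindent\textit{Remark.\;} Statement (a2) alone also follows from the Hausdorff dimension argument of \cite{fmz}, and the use of nets in $\Sigma$ goes back to the lower bound in \eqref{eq:matousek}. For $\alpha=1$ and $n=2p+1$, statements (a1) and (b1) give the rate $1/p$, while (b3) limits linear encoders to $1/(2p)$. Passing to $n=2p+2$ does not improve the optimal rate: only every second latent variable does.

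\subsubsection{Second Order Elliptic PDEs}
Let $\Omega\subset\R^d$ be a bounded domain. We measure $\cond_{\mup}$ and $\adve_{\mup}$ in $L^\infty$, and $f_{\mup}$ in $H^{-1}(\Omega)$. We assume that $\adve_{\mup}$ is divergence free and that $\cond_{\mup}$ is uniformly elliptic, with a constant independent of $\mup$.

\begin{theorem}
\label{th:pde}
Let $\Theta\subset\R^p$ be compact, and let $\cond_{\mup},\adve_{\mup},f_{\mup}$ be $\alpha$-H\"older in $\mup$. Let $\cS$ be the set of weak solutions of \eqref{eq:pde}, viewed in $V=H^1_0(\Omega)$ or in $V=L^2(\Omega)$. Then:
\begin{itemize}
\item[i)] $\mindim(\cS)\le2\lfloor p/\alpha\rfloor+1$, and $\delta_{n,\gamma}(\cS)\le C\gamma^{-\kappa+\eta}$ for all $\gamma\ge1$ and $\eta>0$, where $C$ depends on $n$, $\eta$ and the data;
\item[ii)] the same holds for the Galerkin solutions in any finite dimensional subspace $V_h\subset H^1_0(\Omega)$, with $C$ independent of $V_h$;
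\item[iii)] the lower bounds \textnormal{(b1)--(b3)} are realized by problems $-\Delta u=f_{\mup}$, $\mup\in[0,1]^p$, whose sources have H\"older constants bounded independently of $\gamma$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $a_{\mup}$ be the bilinear form of \eqref{eq:pde}. The transport term vanishes on the diagonal, so these forms are uniformly coercive on $H^1_0(\Omega)$. By the Lax--Milgram lemma, the solutions exist and are uniformly bounded. For $w:=\up-u_{\mup'}$ we have
\[
a_{\mup}(w,w)=\langle f_{\mup}-f_{\mup'},w\rangle+(a_{\mup'}-a_{\mup})(u_{\mup'},w)\le C|\mup-\mup'|^\alpha\|w\|_{H^1_0}.
\]
Thus the parametric map is $\alpha$-H\"older in both norms. The same computation applies in $V_h$ with the same constants, so (i) and (ii) follow from Theorem \ref{th:param}.

For (iii), build the examples of Theorem \ref{th:param} in a fixed subspace of $H^1_0(\Omega)$ of dimension $2k+3$, and set $f_{\mup}:=-\Delta\up$. On that subspace, $-\Delta$ is bounded from either norm into $H^{-1}(\Omega)$.
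\end{proof}

\noindent\textit{Remark.\;} In particular, the bound $2p+1$ of \cite[Theorem 4]{fmz} is attained by a Poisson problem whose source is Lipschitz continuous in the parameters.

\section{Conclusions}
\label{sec:conclusions}
We have determined the worst-case rate at which an autoencoder of fixed latent dimension can trade stability for accuracy. For Lipschitz parametric maps, $2p+1$ is the first dimension at which this rate is positive, and a nonlinear encoder is needed to attain it. The constants do not depend on the high-fidelity discretization. The same analysis gives the exact exponent of the worst-case distortion of finite metric spaces in $\R^n$, for every $n$.

It remains open whether one can take $\eta=0$ in Theorem \ref{th:finite}, and hence in Theorem \ref{th:param}. Our proof loses in the preliminary embedding into $\R^m$ and in the strict inequality $s<k$, on which both Claims rely. The results also concern the existence of stable encoders and decoders only. We have not studied the size or the training of neural networks that realize them.

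\appendix

\section{Construction of the covers}
\label{app:covers}
We use the notation of the proof of Theorem \ref{th:finite}. Sums over $\ell$ run over integer powers of $2$. The point of the first lemma is that the exponent is $s-1$ rather than $s$, which keeps the constants from accumulating across scales.

\begin{lemma}
\label{lem:balls}
For every family $\cF$ and integer $M\ge1$, $P(\cF^{[M]})\le CM^{s-1}P(\cF)$.
\end{lemma}

\begin{proof}
Let $Q\in\cQ(\cF^{[M]})$ have side $\ell$. It contains a point $x$ of a $\rho_{\cF}$-ball of radius $M$ whose diameter in $\R^m$ is at least $\ell$. Set $g:=|\cdot-x|$. There is a path $x=x_0,\dots,x_t$ in the graph of $\cF$ with $t\le2M$ and $g(x_t)\ge\ell/2$, and we stop it at the first such point. For $i<t$, let
\[
a_i:=\min\{\ell,|x_{i+1}-x_i|\},\qquad I_i:=[g(x_i),\,g(x_i)+a_i].
\]
The intervals $I_i$ cover $[0,\ell/2)$, and those with $a_i<\ell/(8M)$ have total length at most $\ell/4$.

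For each remaining $i$, let $Q_i\ni x_i$ be the dyadic cube with $\ell(Q_i)\le a_i<2\ell(Q_i)$. It belongs to $\cQ(\cF)$, lies in a neighbor of $Q$, and satisfies $\ell<16M\ell(Q_i)$. Moreover, $I_i$ is contained in the interval of length $3\ell(Q_i)$ starting at $\inf_{Q_i}g$, which depends only on the cube. Summing over the \emph{distinct} cubes $Q'$ among the $Q_i$, we obtain
\[
\ell^s\le12\,\ell^{s-1}\sum_{Q'}\ell(Q').
\]
A given $Q'$ is used by at most $3^m$ cubes $Q$ of each side. Since $s>1$,
\[
P(\cF^{[M]})\le12\cdot3^m\sum_{Q'\in\cQ(\cF)}\ell(Q')\sum_{\ell<16M\ell(Q')}\ell^{s-1}\le CM^{s-1}P(\cF).\qedhere
\]
\end{proof}

\begin{lemma}
\label{lem:merge}
For every family $\cF$ there is a family $\cU$ such that each member of $\cF$ is contained in a member of $\cU$, no point lies in more than $k$ members of $\cU$, and $P(\cU)\le CP(\cF)$.
\end{lemma}

\begin{proof}
Fix a power of two $\Lambda\ge\diam X$. Let $\cD_1,\dots,\cD_k$ be the translates of the dyadic system by $k$ independent uniform vectors of $[0,\Lambda)^m$. We say that $\cD_i$ \textit{cuts} a set at scale $\ell\le\Lambda$ if no cube of $\cD_i$ of side $\ell$ contains the set. A set that is cut at some scale is cut at all smaller scales. A cube of side $a$ is cut by $\cD_i$ at scale $\ell$ with probability at most $ma/\ell$.

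For $B\in\cF$, let $\ell_i(B)$ be the largest scale at which $\cD_i$ cuts $B$, or $0$ if there is none. Give $B$ a color $i$ that minimizes $\ell_i(B)$. Within each color, join two sets when they intersect, and let $\cU$ consist of the unions of the connected components. The first two properties are then clear.

Let $Q\in\cQ(\cU)$ have side $\ell$. Pick $x\in Q\cap U$, where $U\in\cU$ has diameter at least $\ell$, and let $i$ be the color of $U$. The cube of $\cD_i$ of side $\ell$ that contains $x$ does not contain $U$. By connectedness, some $B\in\cF$ of color $i$ meets this cube, at a point $y$, without being contained in it. Thus $\ell_i(B)\ge\ell$. By the choice of the color, all $k$ systems cut $B$ at scale $\ell$.

Let $Q'\ni y$ be the largest dyadic cube with $\ell(Q')\le\min\{\ell,\diam B\}$, so that $Q'\in\cQ(\cF)$. The concentric cube $5Q'$ either contains $B$ or has side $5\ell$. In both cases, all $k$ systems cut it at scale $\ell$. Since $|x-y|<\ell$, the cube $Q$ is a neighbor of the dyadic cube of side $\ell$ that contains $Q'$. Hence each pair $(Q',\ell)$ accounts for at most $3^m$ cubes $Q$. By independence, and because $s<k$,
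\[
\mathbb{E}\,P(\cU)\le3^m\sum_{Q'\in\cQ(\cF)}\;\sum_{\ell\ge\ell(Q')}\ell^s\left(\frac{5m\,\ell(Q')}{\ell}\right)^k\le CP(\cF).
\]
Some choice of the translations therefore gives the required bound.
\end{proof}

\noindent\textbf{Proof of Claim 1.} Apply Lemma \ref{lem:merge} to the family formed by $\cF^{[14kK]}$ and by all pairs $\{x,y\}$ with $|x-y|\le\tau$. By Lemma \ref{lem:balls} and \eqref{eq:content}, its content is at most $CK^{s-1}P(\cF)+2N\tau^s$.\qed

\section{Refinement of the maps}
\label{app:maps}

\begin{lemma}
\label{lem:union}
If a set $W\subset X$ meets every member of $\cF$, then the union $Y$ of the members of $\cF$ satisfies $P(Y)\le C(P(W)+P(\cF))$.
\end{lemma}

\begin{proof}
By \eqref{eq:content}, $\diam Y\le2P(W)^{1/s}+4P(\cF)^{1/s}$. Let $Q$ be a cube counted in $P(Y)$, and let $B\in\cF$ meet it. If $\diam B\ge\ell(Q)$, then $Q$ is counted in $P(\cF)$. Otherwise, some neighbor $Q'$ of $Q$ meets $W$. Then either $Q'$ is counted in $P(W)$, or $\diam W<\ell(Q')\le\diam Y$. There are at most $2^m$ cubes of the latter kind for each side. Hence
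\[
P(Y)\le P(\cF)+3^mP(W)+2\cdot6^m(\diam Y)^s.\qedhere
\]
\end{proof}

In the next two lemmas, $\cU$ is a cover of $X$ with no point in more than $k$ members, and $F$ is $(\cU,\tau)$-flat. Partition $\R^n$ into a grid of half-open cubes of side $\tau$, called \textit{cells}. Fix a point $x_U$ in each $U\in\cU$, and say that $U$ \textit{lies over} the cell that contains $F(x_U)$.

A \textit{grouping} is a partition of $\cU$ into classes, each lying over a single cell. The union $G$ of a class is a \textit{group}, and $c_G$ is the center of its cell. Groups coming from different classes are regarded as distinct. Each point lies in at most $k$ groups, and
\begin{equation}
\label{eq:center}
|F(x)-c_G|\le3\tau/2\qquad\forall x\in G.
\end{equation}
In particular, the groups that meet a group over a given cell lie over at most $7^n$ cells.

A \textit{simplex} is a nonempty set of groups with a common point, and its \textit{carrier} is the union of these groups. The \textit{load} of the grouping is the maximum, over all cells, of the number of simplices that contain a group lying over that cell.

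\begin{lemma}
\label{lem:perturb}
There is $c=c(k)>0$ with the following property. Let $\cF\prec_K\cU$, let $q\ge2$ be an integer, and consider a grouping with load $\nu\le cK^{k-n/q}$. Then there is an $(\cF,\tau/K)$-flat map $F'$, with $|F'-F|\le5\tau/2$, under which the preimage of each ball of radius $11\tau/K$ is covered by fewer than $q$ carriers.
\end{lemma}

\begin{proof}
Let $M:=14kK$. With the convention that the distance to the empty set is infinite, define
\[
\psi_G(x):=\min\{M,\rho_{\cF}(x,X\setminus G)\},\qquad\varphi_G:=\psi_G\Big/\sum_{G'}\psi_{G'}.
\]
The denominator is at least $M$ because $\cF\prec_K\cU$, and $\varphi_G(x)>0$ exactly when $x\in G$. Let $z_G$ be independent random points, uniform in $c_G+[-\tau,\tau]^n$, and set
\[
F'(x):=\sum_G\varphi_G(x)z_G.
\]
By \eqref{eq:center}, $|F'-F|\le5\tau/2$.

If $x$ and $y$ share a member of $\cF$, then $\sum_G|\psi_G(x)-\psi_G(y)|\le2k$, and so $\sum_G|\varphi_G(x)-\varphi_G(y)|\le4k/M$. The two points also share a member of $\cU$. Hence $|z_G-F(x)|\le7\tau/2$ whenever $G$ contains $x$ or $y$, and
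\[
|F'(x)-F'(y)|=\Big|\sum_G(\varphi_G(x)-\varphi_G(y))(z_G-F(x))\Big|\le\frac{14k\tau}{M}=\frac\tau K.
\]
Thus $F'$ is flat for every outcome. It remains to choose the points $z_G$.

For a simplex $\sigma$, let $[\sigma]$ be the convex hull of $\{z_G\}_{G\in\sigma}$. It lies within $4\tau$ of $c_G$ for every $G\in\sigma$. For each fixed $z\in\R^n$ we have
\begin{equation}
\label{eq:hit}
\mathbb{P}\big(\textnormal{dist}(z,[\sigma])\le12\tau/K\big)\le CK^{k-1}K^{-n}=CK^{-k}.
\end{equation}
Indeed, every point of $[\sigma]$ is within $4k\tau/K$ of a convex combination whose coefficients are multiples of $1/K$, and there are at most $(K+1)^{k-1}$ of these. Each of them has a coefficient of size at least $1/k$, so its law has density at most $(k/(2\tau))^n$.

Consider $q$ simplices, no two of which have a group in common. Their \textit{bad event} is that some ball of radius $11\tau/K$ meets all $q$ hulls. In that case, some point of the lattice $(\tau/K)\mathbb{Z}^n$ is within $12\tau/K$ of all the hulls. This point is within $10\tau$ of $c_G$, for a fixed group $G$ of the first simplex, so there are at most $(21K)^n$ candidates. The hulls are independent, and \eqref{eq:hit} bounds the probability of the bad event by $(21K)^n(CK^{-k})^q$.

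A bad event is empty unless all the centers involved are within $19\tau$ of each other. After discarding the empty events, each event shares variables with at most $(C\nu)^q$ events. Since
\[
\mathrm{e}\,(21K)^n(CK^{-k})^q(C\nu)^q\le\mathrm{e}\,21^n(C^2c)^q\le1
\]
for small $c$, (T4) provides an outcome in which no bad event occurs.

Finally, let $B$ be a ball of radius $11\tau/K$. Among the simplices whose hulls meet $B$, choose a maximal collection in which no two have a group in common. It has fewer than $q$ elements. If $F'(x)\in B$, then the hull of the simplex $\{G:x\in G\}$ meets $B$. By maximality, this simplex has a group in common with a chosen one, whose carrier therefore contains $x$.
\end{proof}

\begin{lemma}
\label{lem:group}
Let $T>0$ and $A\ge1$. If $P(\cU)\le T$ and $F$ is $(\tau,AT)$-thin, then there is a grouping with load at most $CA\lambda^k$ in which every group has content at most $CT$. The constant $C$ does not depend on $A$.
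\end{lemma}

\begin{proof}
Fix a cell, and let $Y$ be the set of the points $x_U$ with $U$ lying over it. Thinness gives $P(Y)\le AT$. For a dyadic cube $Q$, let $w(Q)$ be the sum of $\ell(Q')^s$ over all dyadic cubes $Q'\subseteq Q$ that meet $Y$. Note that
\[
P(Y\cap Q)\le w(Q)\le2N\ell(Q)^s.
\]
Call $Q$ \textit{heavy} if $w(Q)>T$. There are at most $A+2^m$ heavy cubes of any given side $\ell$. Indeed, if $\ell\le\diam Y$ their weights add up to at most $P(Y)$, and otherwise at most $2^m$ cubes of side $\ell$ meet $Y$.

\smallskip\noindent\textit{The classes.}
The \textit{label} of a set $U$ over the cell is the smallest dyadic cube that contains $x_U$, has side at least $\diam U$, and has a heavy parent. To see that it exists, let $\ell_1$ be the least power of two with $\ell_1^s>T$. Then $\diam U<\ell_1$, because $P(\cU)\le T$, and the cube of side $\ell_1$ that contains $x_U$ has a heavy parent. On the other hand, heavy cubes have side larger than $(T/(2N))^{1/s}$. So the labels are well defined, and their sides satisfy
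\[
\tfrac12\big(T/(2N)\big)^{1/s}<\ell\le2T^{1/s}.
\]
At most $\lambda$ different sides occur. We put two sets in the same class when they have the same cell and the same label. There are at most $2^m\lambda(A+2^m)$ groups over each cell.

\smallskip\noindent\textit{The content of a group.}
Let $W$ be the set of the points $x_U$ of a class with label $Q$. If $Q$ is not heavy, then $P(W)\le w(Q)\le T$. If $Q$ is heavy, the minimality of the label forces $\diam U>\ell(Q)/2$ for all $U$ in the class. Every cube counted in $P(W)$ has side at most $\ell(Q)/2$, so it belongs to $\cQ(\cU)$, and again $P(W)\le T$. By Lemma \ref{lem:union}, the group has content at most $CT$.

\smallskip\noindent\textit{The load.}
Let $G$ have label $Q$, and suppose that it meets a group whose label $Q'$ satisfies $\ell(Q')\ge\ell(Q)$. Then $Q$ and $Q'$ contain points at distance at most $2\ell(Q')$. This leaves $7^n$ choices for the cell of the second group, $\lambda$ choices for $\ell(Q')$, and $5^m$ choices for $Q'$ once its side is fixed. Hence at most $(7^n5^m\lambda)^{k-1}$ simplices have $G$ as a group with a label of least side.

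If a simplex contains a group over a given cell, then all its groups lie over $7^n$ fixed cells, which carry at most $CA\lambda$ groups. The load is therefore at most $CA\lambda^k$.
\end{proof}

\noindent\textbf{Proof of Claim 2.} Fix an integer $q\ge2$ such that $k-n/q>s$. We apply Lemma \ref{lem:perturb} twice, and choose $C_1$, $K_2$ and $K_1$ at the end. We shall use the following consequence of Lemma \ref{lem:union}, with $W$ a common point: if all groups have content at most $T'$, then all carriers have content at most $CT'$.

\smallskip\noindent\textit{Spreading.}
Take the grouping of Lemma \ref{lem:group} with $A=C_1R^s$. Lemma \ref{lem:perturb} applies to $\cU'\prec_{K_1}\cU$, with this $q$, provided that
\begin{equation}
\label{eq:K1}
C\,C_1K_2^s\lambda^k\le cK_1^{k-n/q-s}.
\end{equation}
Set $\tau':=\tau/K_1$. We obtain a $(\cU',\tau')$-flat map $F'$ under which the preimage of each cell of side $\tau'$ is covered by fewer than $q$ sets $W_i$, each of content at most $CT$.

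\smallskip\noindent\textit{Separating.}
We now work with $\cU'$, $F'$ and $\tau'$. Over each cell, group the sets $U\in\cU'$ according to the first $i$ such that $x_U\in W_i$. By Lemma \ref{lem:union}, these groups have content at most $CT$. Their carriers then have content at most $C_*T$, where $C_*\ge1$ depends only on $k,m,s$, and not on $A$, $K_1$ or $K_2$.

There are fewer than $q$ groups over each cell, so the load is at most $(7^nq)^k$. Since $k-n/2=1/2$, Lemma \ref{lem:perturb} applies to $\cU''\prec_{K_2}\cU'$, with $2$ in place of $q$, provided that
\begin{equation}
\label{eq:K2}
(7^nq)^k\le cK_2^{1/2}.
\end{equation}
It yields a $(\cU'',\tau/R)$-flat map $F''$ under which the preimage of each ball of radius $11\tau/R$ lies in a single carrier. Thus $F''$ is $(\tau/R,C_*T)$-thin, and $|F''-F|\le\frac52(\tau+\tau')\le4\tau$.

\smallskip
Set $C_1:=C_*$. Let $K_2\ge2C_0$ be the least integer satisfying \eqref{eq:K2}, and then let $K_1\ge2C_0$ be the least integer satisfying \eqref{eq:K1}. Then $K_2$ is a constant and $K_1\le C\lambda^C$.\qed

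\section{An auxiliary result on H\"older parametrizations}

The following is a standard construction of Cantor type; compare \cite{bv}.

\begin{lemma}
\label{lem:digits}
Let $r,J\ge1$ be integers and $\theta\in\{1,2\}$. Define
\[
\Gamma:=\Big\{\sum_{i=1}^J2^{-\theta pi}a_i\;:\;a_i\in\{0,\dots,2^p-1\}^r\Big\},\qquad Z:=\sum_{i=1}^J2^{i(r-\theta p/\alpha)}.
\]
There is an $\alpha$-H\"older map $v:[0,1]^p\to\R^r$, with constant at most $2^pZ^\alpha$, whose image contains $\Gamma$. The value $J=\infty$ is allowed if $Z$ is finite.
\end{lemma}

\begin{proof}
Fix a bijection $a\mapsto a'$ from $\{0,\dots,2^p-1\}^r$ onto $\{0,\dots,2^r-1\}^p$. Let $\omega_i:=Z^{-1}\sum_{l=i}^J2^{l(r-\theta p/\alpha)}\le1$, with $\omega_{J+1}:=0$ if $J$ is finite. To each sequence of digits associate
\[
x:=\sum_i2^{-ri}\omega_ia_i'\in[0,1]^p,\qquad y:=\sum_i2^{-\theta pi}a_i\in\Gamma.
\]
Suppose that two sequences first differ at position $i$. Since $\omega_i$ decreases, the corresponding points satisfy
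\[
|x-\tilde x|\ge2^{-ri}(\omega_i-\omega_{i+1})=Z^{-1}2^{-\theta pi/\alpha},\qquad|y-\tilde y|\le2^p\,2^{-\theta pi}.
\]
So $x\mapsto y$ is well defined and has the stated H\"older constant. We extend it by (T1).
\end{proof}

\end{document}
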